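\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[english]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\ep}{\varepsilon}
\newcommand{\co}{\operatorname{co}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ja}{\operatorname{Ja}}
\newcommand{\cont}{\mathfrak c}

\begin{document}
\title{A Grothendieck space with the Schur property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantitative James theorem takes its sharpest form when weak non-compactness is witnessed by a weak$^*$ null sequence of functionals. Such witnesses never exist precisely in Grothendieck spaces, and it is an old question whether a non-reflexive Grothendieck space has to contain $c_0$. We show that it need not: {\it there is an infinite-dimensional Grothendieck space with the Schur property and finite cotype.} In particular, the Grothendieck property does not imply Pe\l czy\'nski's property (V), which answers a question of Diestel. More generally, every Banach space $E$ embeds isometrically into a Grothendieck space $G$ such that $G/E$ has the Schur property and finite cotype. We also construct a separable Banach space whose dual is a non-reflexive Grothendieck space of finite cotype.
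\end{abstract}

\maketitle

\section{Introduction}

By James' compactness theorem \cite{jam}, on each closed convex bounded set which is not weakly compact some functional fails to attain its supremum. Cascales, Kalenda and Spurn\'y \cite{CKS} measured the size of this failure. Their estimate is best when non-compactness can be detected by a weak$^*$ null sequence of functionals, and they pointed out that in $\ell_\infty$ it never can. The spaces sharing this feature of $\ell_\infty$ are the \emph{Grothendieck spaces}, that is, those in whose dual every weak$^*$ null sequence is weakly null \cite{gro}.

Non-reflexive examples include the infinite-dimensional von Neumann algebras \cite{pfi}, the space $H^\infty$ \cite{bou-h}, and the $C(K)$ spaces of Talagrand \cite{tal} and Haydon \cite{hay}, which do not contain $\ell_\infty$. All of these have Pe\l czy\'nski's property (V), and hence contain $c_0$. The question whether every Grothendieck space has property (V) goes back to Diestel \cite{die}. The survey \cite{GK} records it as open, along with the weaker question whether every non-reflexive Grothendieck space contains $c_0$, and we know of no later solution. Both questions have a negative answer:

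\begin{thm}\label{int-schur}
There is an infinite-dimensional Grothendieck space $G$ which has the Schur property and finite cotype. It is isomorphic to the quotient of $\ell_1(\cont)$ by a subspace isomorphic to $\ell_1(\cont)$, and all its duals of even order are Grothendieck spaces as well.
\end{thm}

Let us fix the notation. Banach spaces are real, subspaces are closed, $B_E$ is the closed unit ball of $E$, and $\cont$ is the cardinality of the continuum. A space has the \emph{Schur property} if its weakly null sequences are norm null. By the Maurey--Pisier theorem \cite{MP}, a space fails to have \emph{finite cotype} if and only if it contains a $(1+\ep)$-isomorphic copy of $\ell_\infty^n$ for all $n\in\N$ and $\ep>0$. Either property excludes $c_0$. We write $\ell_1(I,Y)$ for the $\ell_1$-sum of copies of $Y$ indexed by a set $I$.

\medskip
Theorem~\ref{int-schur} is a special case of our main result, Theorem~\ref{main}. That theorem embeds an arbitrary Banach space into a Grothendieck space with a Schur quotient, and it gives the Grothendieck property in the form of an inequality between the following two quantities.

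\begin{definition}
For a bounded sequence $(x_n^*)$ in $E^*$ put
$$
\alpha(x_n^*)=\sup_{x\in B_E}\limsup_n|x_n^*(x)|,\qquad
\beta(x_n^*)=\sup_{x^{**}\in B_{E^{**}}}\limsup_n|x^{**}(x_n^*)|.
$$
\end{definition}

Thus $E$ is a Grothendieck space if and only if $\alpha(x_n^*)=0$ implies $\beta(x_n^*)=0$. Inequalities of this kind were introduced by Bendov\'a \cite{ben}.

A separable Grothendieck space is reflexive. Our second example shows that the phenomenon nevertheless occurs in the dual of a separable space.

\begin{thm}\label{int-dual}
There is a separable Banach space $X$ such that $X^*$ is a non-reflexive Grothendieck space of finite cotype. The space $X^*$ is isomorphic to the kernel of a weak$^*$ continuous linear surjection of $\ell_\infty$ onto itself, and $X$ has the Schur property and finite cotype.
\end{thm}

Both examples come from one construction. It is a version of the iterated push-outs of Pisier \cite{pis} and of Bourgain and Pisier \cite{BP}, with all the push-outs performed at once. What we exploit is that the subspace divided out is then a copy of $\ell_1(\Lambda)$ for some set $\Lambda$. The Grothendieck property has different causes in the two examples. The space $G$ inherits it from $\ell_\infty$ through approximately linear maps $B_{\ell_\infty}\to G$. The space $X^*$ inherits it through a nonlinear retraction $\ell_\infty\to X^*$.

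Section~\ref{S-measures} relates the Grothendieck property to the quantities of \cite{CKS} and contains two lemmas on sequences of functionals. The general construction is given in Section~\ref{S-quotients}, and the main result is proved in Section~\ref{S-main}. Section~\ref{S-V} draws the consequences for property (V). The last section is devoted to Theorem~\ref{int-dual}.

\section{Measures of weak non-compactness in Grothendieck spaces}\label{S-measures}

Let $H$ be a bounded subset of a Banach space $E$. Following \cite{CKS}, let $\Ja_E(H)$ be the infimum of those $\ep>0$ for which each $x^*\in E^*$ attains the value $\sup x^*(H)$ at a point of $\overline H^{w^*}\subset E^{**}$ within distance $\ep$ of $E$. Further, let
$$
\gamma(H)=\sup\bigl|\lim_i\lim_j x_i^*(x_j)-\lim_j\lim_i x_i^*(x_j)\bigr|,
$$
where the supremum is over all sequences $(x_j)$ in $H$ and $(x_i^*)$ in $B_{E^*}$ for which the limits exist. The quantity $\gamma_0(H)$ is defined in the same way, using only weak$^*$ null sequences $(x_i^*)$. The set $H$ is relatively weakly compact if and only if $\gamma(H)=0$. It is shown in \cite[Sections~3 and~6]{CKS} that
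\begin{equation}\label{eq-cks}
\max\{\tfrac12\gamma(H),\gamma_0(H)\}\le \Ja_E(H)\le\gamma(H),
\end{equation}
and that $\Ja_E(H)=\gamma_0(H)$ when $B_{E^*}$ is weak$^*$ angelic. The next simple observation describes the opposite extreme.

\begin{prop}\label{prop-gamma0}
A Banach space $E$ is a Grothendieck space if and only if $\gamma_0(H)=0$ for every bounded set $H\subset E$.
\end{prop}

\begin{proof}
Let $E$ be a Grothendieck space and let $(x_j)$, $(x_i^*)$ be as in the definition of $\gamma_0(H)$. If $x^{**}$ is a weak$^*$ cluster point of $(x_j)$, then $\lim_j x_i^*(x_j)=x^{**}(x_i^*)$, and this tends to $0$.

Conversely, suppose that $E$ is not a Grothendieck space. Then there are a weak$^*$ null sequence $(x_i^*)$ in $B_{E^*}$ and $x^{**}\in B_{E^{**}}$ with $x^{**}(x_i^*)\to t\ne0$. By Goldstine's theorem there are $x_j\in B_E$ with $\lim_j x_i^*(x_j)=x^{**}(x_i^*)$ for each $i$. Hence $\gamma_0(B_E)\ge|t|$.
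\end{proof}

Our first lemma is a form of James' distortion argument \cite{jam2}.

\begin{lemma}\label{lem-blocks}
Let $(x_n^*)$ be a bounded sequence in $E^*$, let $0<b<\beta(x_n^*)$ and $0<\ep<1$. Then there are $d\ge b$ and sequences $(g_n)$ in $E^*$ and $(x_k)$ in $B_E$ such that $\alpha(g_n)\le\alpha(x_n^*)$,
$$
\|g_n\|\le(1+\ep)d\ \text{ for all } n,\qquad g_n(x_k)\ge(1-\ep)d\ \text{ for } n\le k.
$$
\end{lemma}

\begin{proof}
After passing to a subsequence, there is $x^{**}\in B_{E^{**}}$ with $x^{**}(x_n^*)\ge b$ for all $n$. The numbers $d_m=\dist(0,\co\{x_l^*:l\ge m\})$ increase to a finite limit $d\ge b$. Fix $m$ with $d_m>(1-\ep)d$, and choose $g_n\in\co\{x_l^*:l\ge m+n\}$ with $\|g_n\|\le(1+\ep)d$. Clearly $\alpha(g_n)\le\alpha(x_n^*)$. The weak$^*$ compact convex sets $\co\{g_1,\dots,g_k\}$ and $(1-\ep)dB_{E^*}$ are disjoint. A norm-one vector $x_k\in E$ separating them has the required property.
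\end{proof}

The second lemma contains everything we need about $\ell_\infty$. It is a variant of the classical proof that $\ell_\infty$ is a Grothendieck space; for related quantitative statements see \cite{kal} and \cite{ben}. Two standard facts enter the proof.
\begin{itemize}
\item The splitting lemma (see \cite[Section~5.2]{AK}): a bounded sequence in $L_1(\lambda)$, with $\lambda$ finite, has a subsequence $(p_n)$ such that $(p_n\chi_{A_n^c})$ is uniformly integrable for some pairwise disjoint measurable sets $A_n$.
\item Rosenthal's lemma \cite[Section~I.4]{DU}: if $(\lambda_n)$ is a bounded sequence of positive finitely additive measures on $\N$, the sets $D_n\subset\N$ are pairwise disjoint and $\ep>0$, then there is an infinite $M\subset\N$ with $\lambda_n\bigl(\bigcup_{m\in M\setminus\{n\}}D_m\bigr)<\ep$ for $n\in M$.
\end{itemize}

\begin{lemma}\label{lem-glue}
Let $(\lambda_n)$ be a bounded sequence of positive functionals on $\ell_\infty$, let $(w_k)$ be a sequence in $B_{\ell_\infty}$ and let $\ep>0$. Then there are $w\in B_{\ell_\infty}$, an infinite set $M\subset\N$ and elements $h_n\in\co\{w_k:k\ge n\}$ such that
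$$
\lambda_n(|w-h_n|)\le\ep,\qquad n\in M.
$$
\end{lemma}

\begin{proof}
We obtain the estimate with $8\ep$ in place of $\ep$. Identify $\ell_\infty$ with $C(\beta\N)$, regard each $\lambda_n$ as a Radon measure, and put $\lambda=\sum_n2^{-n}\lambda_n$. Let $h$ be a weak cluster point of $(w_k)$ in $L_2(\lambda)$. By Mazur's theorem, $h$ lies in the $L_1(\lambda)$-closure of $\co\{w_k:k\ge n\}$ for each $n$. So $|h|\le1$ almost everywhere, and we can choose $h_n\in\co\{w_k:k\ge n\}$ with
\begin{equation}\label{eq-g1}
\int|h_n-h|\,d\lambda_n\le\ep .
\end{equation}

Apply the splitting lemma to the densities $d\lambda_n/d\lambda$. We get an infinite set $M_0$ and pairwise disjoint Borel sets $A_n$, $n\in M_0$. By uniform integrability, any $w_0\in B_{\ell_\infty}$ close enough to $h$ in $L_1(\lambda)$ satisfies
\begin{equation}\label{eq-g2}
\int_{A_n^c}|w_0-h|\,d\lambda_n\le\ep,\qquad n\in M_0.
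\end{equation}
Fix such a $w_0$, and choose compact sets $K_n\subset A_n$ with $\lambda_n(A_n\setminus K_n)\le\ep$.

Next we find indices $n_1<n_2<\cdots$, clopen sets $U_k\supset K_{n_k}$ and infinite sets $M_0\supset M_1\supset\cdots$ such that $n_k\in M_{k-1}$ and $\lambda_n(U_k)<2^{-k}\ep$ for $n\in M_k$. At step $k$, take a finite set of more than $2^k\ep^{-1}\sup_n\|\lambda_n\|$ indices from $M_{k-1}$, all larger than those already chosen. The corresponding compact sets have pairwise disjoint clopen neighborhoods. Every $\lambda_n$ gives measure less than $2^{-k}\ep$ to one of these neighborhoods, and one neighborhood serves for infinitely many $n\in M_{k-1}$. This defines $n_k$, $U_k$ and $M_k$.

The clopen sets $D_{n_k}=U_k\setminus\bigcup_{l<k}U_l$ are pairwise disjoint, and
\begin{equation}\label{eq-g3}
\lambda_{n_k}(A_{n_k}\setminus D_{n_k})\le\ep+\sum_{l<k}\lambda_{n_k}(U_l)\le2\ep .
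\end{equation}
By Rosenthal's lemma there is an infinite $M\subset\{n_k:k\in\N\}$ such that $\lambda_n(V_n)<\ep$ for $n\in M$, where $V_n$ is the closure of $\bigcup_{m\in M\setminus\{n\}}D_m$.

Define $w\in B_{\ell_\infty}$ to be $h_n$ on $D_n\cap\N$ for $n\in M$, and $w_0$ on the rest of $\N$. Let $n\in M$. Then $w=h_n$ on $D_n$, and $w=w_0$ outside the clopen set $D_n\cup V_n$. Therefore
$$
\int|w-h_n|\,d\lambda_n\le2\lambda_n(V_n)+2\lambda_n(A_n\setminus D_n)+\int_{A_n^c}|w_0-h_n|\,d\lambda_n .
$$
By \eqref{eq-g1}--\eqref{eq-g3}, the right-hand side is at most $8\ep$.
\end{proof}

\section{Quotients with an extension property}\label{S-quotients}

In this section we describe the construction and establish those of its properties which are common to both examples.

Let $E$ and $Y$ be Banach spaces, and let $S\subset Y$ be a subspace isometric to $\ell_1$ or to some $\ell_1^n$. Given an infinite set $I$, put
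$$
L=E\oplus_1\ell_1(I,Y),\qquad F=\ell_1(I,S).
$$
Denote by $j:F\to L$ the isometric inclusion and by $J_i:Y\to L$ the embedding of the $i$-th summand. Suppose that operators $u_i:S\to L$, $i\in I$, of norm at most $1$ are given. They define an operator $u:F\to L$ of norm at most $1$ by $u((s_i))=\sum_iu_is_i$. We set
\begin{equation}\label{eq-constr}
\partial=j-\tfrac12u,\qquad X=L/\partial F,
\end{equation}
and write $Q:L\to X$ for the quotient map. The values of $u_i$ may lie anywhere in $L$, so no recursion is involved.

\begin{prop}\label{prop-constr}
The following assertions hold.
\begin{itemize}
\item[(i)] $\frac12\|f\|\le\|\partial f\|\le\frac32\|f\|$ for $f\in F$. In particular, $\partial F$ is closed and isomorphic to $\ell_1(\Lambda)$ for an infinite set $\Lambda$.
\item[(ii)] $Q$ is an isometry on $E$, and $X/Q(E)$ is isometric to the quotient of $\ell_1(I,Y)$ by a subspace isomorphic to $F$.
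\item[(iii)] The operator $2QJ_i:Y\to X$ has norm at most $2$ and extends $Qu_i$.
\item[(iv)] Each operator $v:S\to X$ with $\|v\|<1$ equals $Qv'$ for some $v':S\to L$ with $\|v'\|\le1$.
\end{itemize}
\end{prop}

\begin{proof}
Assertion (i) is the triangle inequality. For $x\in E$ and $f\in F$ we have
$$
\|x+\partial f\|\ge\|x+jf\|-\tfrac12\|f\|=\|x\|+\tfrac12\|f\|,
$$
so $Q$ is isometric on $E$. Let $P$ be the projection of $L$ onto $\ell_1(I,Y)$. Then $X/Q(E)=\ell_1(I,Y)/P\partial F$, and $P\partial=j-\frac12Pu$ is an isomorphic embedding, as in (i). This proves (ii).

For $s\in S$ the vector $J_is-\frac12u_is$ belongs to $\partial F$, which gives (iii). For (iv), lift the image of each unit vector of $S$ to a vector in $B_L$.
\end{proof}

If $E=\ell_1$ and $Y$ is isomorphic to some $\ell_1(\Gamma)$, then $X$ is a quotient of one $\ell_1$-space by another. To study such quotients we use two known theorems.
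\begin{itemize}
\item[(K)] (Kalton \cite{kalton}) If $\ell_1$ is a subspace of a separable Banach space $Z$ and $K$ is a compact metric space, then every operator $\ell_1\to C(K)$ extends to $Z$.
\item[(KP)] (Kalton and Pe\l czy\'nski \cite{KP}) If an operator maps an $\mathcal L_1$-space onto a Banach space containing the spaces $\ell_\infty^n$ uniformly, then some operator from its kernel into a Hilbert space is not $2$-summing.
\end{itemize}
An equivalent norm on a subspace extends to an equivalent norm on the whole space, so (K) applies also to isomorphic copies of $\ell_1$. The next proposition combines these theorems. The link between $C(K)$-valued extensions and the Schur property was also found in \cite{KP}; we include a short proof.

\begin{prop}\label{prop-schur}
Let $N$ be a subspace of $\ell_1(\Gamma)$ isomorphic to $\ell_1(\Lambda)$, where $\Lambda$ is infinite. Then $X=\ell_1(\Gamma)/N$ has the Schur property and finite cotype.
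\end{prop}

\begin{proof}
By Grothendieck's theorem (see \cite{DJT}), every operator from $N$ into a Hilbert space is $1$-summing, hence $2$-summing. So $X$ has finite cotype by (KP).

Let $(x_n)$ be weakly null in $X$. We first reduce to the separable case. Let $T:\ell_1(\Lambda)\to N$ be an isomorphism. Choose increasing sequences of countably infinite sets $\Gamma_k\subset\Gamma$ and $\Lambda_k\subset\Lambda$ as follows. The space $\ell_1(\Gamma_1)$ contains a preimage of each $x_n$. The set $\Lambda_k$ is so large that $\dist(y,T\ell_1(\Lambda_k))=\dist(y,N)$ for all $y$ in the separable space $\ell_1(\Gamma_k)$. Finally, $T\ell_1(\Lambda_k)\subset\ell_1(\Gamma_{k+1})$. Then $\ell_1(\bigcup_k\Gamma_k)/T\ell_1(\bigcup_k\Lambda_k)$ is isometric to a subspace of $X$ containing all $x_n$. We may therefore assume that $\Gamma=\Lambda=\N$.

Let $K=(B_{N^*},w^*)$. By (K), the evaluation map $N\to C(K)$ extends to an operator $U:\ell_1\to C(K)$. For $w\in B_{\ell_\infty}$ put
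$$
\rho(w)=w-U^*\delta_{w|_N}.
$$
The map $\rho$ is weak$^*$ continuous and takes values in $N^\perp=X^*$. Fix $\ep>0$. The sets
$$
C_m=\{w\in B_{\ell_\infty}:|\rho(w)(x_n)|\le\ep\text{ for all }n\ge m\}
$$
are weak$^*$ closed and cover $B_{\ell_\infty}$. By Baire's theorem there are $m$, a finite set $A\subset\N$ and $w_0\in B_{\ell_\infty}$ supported by $A$ such that $C_m$ contains every element of $B_{\ell_\infty}$ which agrees with $w_0$ on $A$.

Let $V\subset X$ be the image of $\ell_1(A)$, and let $h\in B_{X^*}$ annihilate $V$. Then $h$ vanishes on $A$, so both $w_0$ and $w_0+h$ belong to $C_m$. Since $h|_N=0$, we have $\rho(w_0+h)-\rho(w_0)=h$. Hence $|h(x_n)|\le2\ep$ for $n\ge m$. Taking the supremum over $h$ gives $\dist(x_n,V)\le2\ep$ for $n\ge m$. As $V$ is finite-dimensional and $\ep$ is arbitrary, the set $\{x_n:n\in\N\}$ is totally bounded. Being weakly null, the sequence $(x_n)$ is norm null.
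\end{proof}

\section{Grothendieck spaces with the Schur property}\label{S-main}

We come to the main result. The idea is to take for $Y$ a renorming of $\ell_1(\cont)$ whose functionals are, up to a small error, functionals on $\ell_\infty$.

\begin{thm}\label{main}
Every Banach space $E$ embeds isometrically into a Banach space $G$ with the following properties.
\begin{itemize}
\item[(i)] $G/E$ has the Schur property and finite cotype.
\item[(ii)] $\beta(x_n^*)\le6\,\alpha(x_n^*)$ for each bounded sequence $(x_n^*)$ in $G^*$. In particular, $G$ is a Grothendieck space.
\item[(iii)] Assertion {\rm(ii)} holds also for every dual of $G$ of even order.
\end{itemize}
\end{thm}

\begin{proof}
Put $B=B_{\ell_\infty}$ and denote by $e_y$, $y\in B$, the unit vectors of $\ell_1(B)$. Let $\pi:\ell_1(B)\to\ell_\infty$ be the operator with $\pi e_y=y$. Let $Y$ be the space $\ell_1(B)$ with the equivalent norm
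$$
\|a\|_Y=\max\{\|\pi a\|_\infty,\tfrac1{12}\|a\|_1\}.
$$
Note that $\|e_y\|_Y\le1$. Fix a sequence $(r_k)$ in $B$ isometrically equivalent to the unit vector basis of $\ell_1$. The vectors $e_{r_k}$ are then isometrically equivalent to this basis in $Y$. Let $S$ be their closed linear span.

\begin{claim}\label{cl-dual}
For each $\varphi\in Y^*$ there is $\mu\in\ell_\infty^*$ with $\|\mu\|\le\|\varphi\|$ and
$$
|\varphi(e_y)-\mu(y)|\le\tfrac1{12}\|\varphi\|,\qquad y\in B.
$$
\end{claim}

\begin{proof}
The map $a\mapsto(\pi a,\frac1{12}a)$ embeds $Y$ isometrically into $\ell_\infty\oplus_\infty\ell_1(B)$. By the Hahn--Banach theorem, $\varphi(a)=\mu(\pi a)+\frac1{12}\psi(a)$ for some $\mu\in\ell_\infty^*$ and $\psi\in\ell_\infty(B)$ with $\|\mu\|+\|\psi\|\le\|\varphi\|$.
\end{proof}

Let us say that a Banach space $Z$ has property (P) if for each sequence $(x_k)$ in $B_Z$ there is an operator $T:Y\to Z$ with $\|T\|\le3$ and $Te_{r_k}=x_k$ for all $k$.

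\begin{claim}\label{cl-groth}
If $Z$ has property {\rm(P)}, then $\beta(x_n^*)\le6\,\alpha(x_n^*)$ for each bounded sequence $(x_n^*)$ in $Z^*$.
\end{claim}

\begin{proof}
Let $0<b<\beta(x_n^*)$ and $0<\ep<\frac15$. Take $d$, $(g_n)$ and $(x_k)$ from Lemma~\ref{lem-blocks}, and take $T$ from property (P). Put $\delta=\frac14(1+\ep)d$. Since $\|T^*g_n\|\le12\delta$, Claim~\ref{cl-dual} gives a bounded sequence $(\mu_n)$ in $\ell_\infty^*$ with
\begin{equation}\label{eq-approx}
|g_n(Te_y)-\mu_n(y)|\le\delta,\qquad y\in B,\ n\in\N.
\end{equation}
In particular, $\mu_n(r_k)\ge(1-\ep)d-\delta$ for $n\le k$.

Apply Lemma~\ref{lem-glue} to the functionals $|\mu_n|$ and the sequence $(r_k)$. We obtain $w\in B$, an infinite set $M$ and $h_n\in\co\{r_k:k\ge n\}$ with $|\mu_n|(|w-h_n|)\le\ep d$ for $n\in M$. For these $n$,
$$
\mu_n(w)\ge\mu_n(h_n)-\ep d\ge(1-2\ep)d-\delta .
$$
Using \eqref{eq-approx} once more, we get
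$$
g_n(Te_w)\ge(1-2\ep)d-2\delta=\tfrac12(1-5\ep)d,\qquad n\in M.
$$
As $\|Te_w\|\le3$, it follows that $\alpha(x_n^*)\ge\alpha(g_n)\ge\frac16(1-5\ep)b$. It remains to let $\ep\to0$ and $b\to\beta(x_n^*)$.
\end{proof}

\begin{claim}\label{cl-bidual}
If $Z$ has property {\rm(P)}, then so does $Z^{**}$.
\end{claim}

\begin{proof}
Let $(x_k^{**})$ be a sequence in $B_{Z^{**}}$. By Goldstine's theorem there is a net of sequences $(x_k^\tau)_k$ in $B_Z$ such that $x_k^\tau\to x_k^{**}$ in the weak$^*$ topology for each $k$. Let $T_\tau$ be the corresponding operators. The set of operators $Y\to Z^{**}$ of norm at most $3$ is compact in the topology of pointwise weak$^*$ convergence. Any cluster point of $(T_\tau)$ maps $e_{r_k}$ to $x_k^{**}$ for all $k$.
\end{proof}

Now choose a cardinal $\kappa\ge\max\{|E|,\cont\}$ with $\kappa^{\aleph_0}=\kappa$, and a set $I$ of cardinality $\kappa$. The space $L=E\oplus_1\ell_1(I,Y)$ has cardinality $\kappa$, and an operator $S\to L$ is determined by a sequence in $L$. So we can let $(u_i)_{i\in I}$ list \emph{all} operators $S\to L$ of norm at most $1$. Let $G$ be the space $X$ defined by \eqref{eq-constr}.

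By Proposition~\ref{prop-constr}(ii), $G$ contains $E$ isometrically. Since $\ell_1(I,Y)$ is isomorphic to $\ell_1(\kappa)$, assertion (i) follows from Propositions~\ref{prop-constr}(ii) and~\ref{prop-schur}.

In view of Claims~\ref{cl-groth} and~\ref{cl-bidual}, it remains to check that $G$ has property (P). Let $(x_k)$ be a sequence in $B_G$, and define $v:S\to G$ by $ve_{r_k}=\frac23x_k$. By Proposition~\ref{prop-constr}(iv), $v=Qu_i$ for some $i\in I$. By Proposition~\ref{prop-constr}(iii), the operator $T=3QJ_i$ has norm at most $3$ and extends $\frac32v$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{int-schur}]
Carry out the preceding proof with $E=\ell_1$ and $\kappa=\cont$. Then $G$ is infinite-dimensional, and both $L$ and $\partial F$ are isomorphic to $\ell_1(\cont)$. Proposition~\ref{prop-schur} therefore applies to $G$ itself.
\end{proof}

Together with \eqref{eq-cks} and Proposition~\ref{prop-gamma0}, this shows that the two lower bounds for $\Ja_E$ can differ as much as possible.

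\begin{cor}
Let $G$ be the space of Theorem~\ref{int-schur}. Then $\gamma_0(H)=0$ for every bounded set $H\subset G$, whereas $\Ja_G(H)>0$ unless $H$ is relatively norm compact.
\end{cor}

\section{Relationship to Pe\l czy\'nski's property (V)}\label{S-V}

A Banach space has \emph{property} (V) if every unconditionally converging operator defined on it is weakly compact \cite{pel}. The identity of a space not containing $c_0$ is unconditionally converging. So a non-reflexive space with property (V) contains $c_0$, and Theorem~\ref{int-schur} has the following consequence.

\begin{cor}\label{cor-V}
There is a non-reflexive Grothendieck space $G$ which is weakly sequentially complete, contains neither $c_0$ nor an infinite-dimensional reflexive subspace, and fails property {\rm(V)}. All duals of $G$ of even order are Grothendieck spaces of finite cotype which fail property {\rm(V)}.
\end{cor}

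\begin{proof}
The properties of $G$ follow from the Schur property. Finite cotype passes to the bidual by the principle of local reflexivity.
\end{proof}

In fact, being a subspace of a Grothendieck space is compatible with each of these restrictions in full generality.

\begin{cor}\label{cor-embed}
Consider one of the following properties: the Schur property, weak sequential completeness, not containing $c_0$, finite cotype. A Banach space has this property if and only if it embeds isometrically into a Grothendieck space which has it.
\end{cor}

\begin{proof}
Each of the four properties passes to subspaces, and each is a three-space property (see \cite{CG}). The quotient $G/E$ in Theorem~\ref{main} has all four.
\end{proof}

Another problem from \cite{die}, also discussed in \cite{GK}, is not settled here: must $E$ be reflexive if both $E$ and $E^*$ are Grothendieck spaces? The dual of a Grothendieck space is weakly sequentially complete. Hence a counterexample would itself be weakly sequentially complete, and no space containing $c_0$ can serve. The space of Theorem~\ref{int-schur} meets this requirement, which suggests the following question.

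\begin{question}\label{q-dual}
Let $G$ be the space of Theorem~\ref{int-schur}. Is $G^*$ a Grothendieck space? More generally, is the kernel of every weak$^*$ continuous linear surjection $\ell_\infty(\Gamma)\to\ell_\infty(\Lambda)$ a Grothendieck space?
\end{question}

\section{The case of a separable predual}\label{S-dual}

In this section we take $Y$ finite-dimensional. Then the Grothendieck property appears in the dual of the space \eqref{eq-constr}. We start with a criterion, in which a nonlinear retraction corrects the element produced by Lemma~\ref{lem-glue}. It is similar in spirit to Bourgain's treatment of $H^\infty$ in \cite{bou-h}.

Call a map $\Phi:\ell_\infty(\Gamma)\to\ell_\infty(\Lambda)$ \emph{dominated} if there is a positive bounded linear operator $P:\ell_\infty(\Gamma)\to\ell_\infty(\Lambda)$ such that
$$
|\Phi(w)-\Phi(w')|\le P|w-w'|,\qquad w,w'\in\ell_\infty(\Gamma).
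$$
Linear combinations and compositions of dominated maps are dominated. The adjoint of an operator $\ell_1(\Lambda)\to\ell_1(\Gamma)$ is dominated as well: replace the entries of its matrix by their absolute values.

\begin{prop}\label{prop-retract}
Let $Z$ be a subspace of $\ell_\infty$. Suppose that a map $\rho:B_{\ell_\infty}\to Z$ is the uniform limit on $B_{\ell_\infty}$ of dominated maps $\rho_m:\ell_\infty\to\ell_\infty$, each of which fixes the points of $Z$. Then $Z$ is a Grothendieck space.
\end{prop}

\begin{proof}
Suppose not. By Lemma~\ref{lem-blocks} and rescaling, there are $c>0$, a weak$^*$ null sequence $(g_n)$ in $B_{Z^*}$ and a sequence $(w_k)$ in $B_Z$ with $g_n(w_k)\ge c$ for $n\le k$. Extend each $g_n$ to $\mu_n\in B_{\ell_\infty^*}$. Fix $m$ such that $\|\rho-\rho_m\|\le c/4$ on $B_{\ell_\infty}$, and let $P$ dominate $\rho_m$.

Apply Lemma~\ref{lem-glue} to the positive functionals $\lambda_n=|\mu_n|\circ P$. We obtain $w\in B_{\ell_\infty}$, an infinite set $M$ and $h_n\in\co\{w_k:k\ge n\}$ with $\lambda_n(|w-h_n|)\le c/4$ for $n\in M$. Since $h_n\in Z$, we have $\rho_m(h_n)=h_n$. Thus for $n\in M$,
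$$
g_n(\rho(w))\ge\mu_n(\rho_m(w))-\frac c4\ge\mu_n(h_n)-\lambda_n(|w-h_n|)-\frac c4\ge\frac c2 .
$$
This is impossible, as $\rho(w)\in Z$ and $(g_n)$ is weak$^*$ null.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{int-dual}]
Let $n=27$, $\Delta=\{-1,1\}^n$ and $Y=\ell_\infty(\Delta)$. The coordinate functions $r_k(\sigma)=\sigma_k$ span a subspace $S$ of $Y$, which we identify isometrically with $\ell_1^n$. Take $E=\ell_1$ and $I=\N$. Let $(u_i)$ be a norm dense sequence in the set of operators $S\to L$ of norm at most $1$, and define $X$ by \eqref{eq-constr}.

The space $X$ is separable and contains $\ell_1$, so $X^*$ is not reflexive. Both $L$ and $F$ are isomorphic to $\ell_1$. Hence $X$ has the Schur property and finite cotype by Proposition~\ref{prop-schur}. Moreover, $X^*=\ker\partial^*$, and $\partial^*$ is surjective because $\partial$ is an embedding. Two claims remain to be proved.

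\begin{claim}\label{cl-cotype}
$X^*$ has finite cotype.
\end{claim}

\begin{proof}
We first recall why every projection $R$ of $Y$ onto $S$ has norm at least $3$. Write $Ry=\sum_k\nu_k(y)r_k$ with $\nu_k\in\ell_1(\Delta)$. Then $\|\nu_k\|\ge\nu_k(r_k)=1$, and $\|\sum_k\pm\nu_k\|\le\|R\|$ for all choices of signs. Averaging over the signs and using Khintchine's inequality with constant $1/\sqrt3$, we get
$$
\|R\|\ge\frac1{\sqrt3}\sum_{\sigma\in\Delta}\Bigl(\sum_k\nu_k(\sigma)^2\Bigr)^{1/2}\ge\frac1{\sqrt{3n}}\sum_k\|\nu_k\|\ge\sqrt{n/3}=3 .
$$

Suppose that $X^*$ does not have finite cotype, and let $\ep>0$ be small. There are $f_1,\dots,f_n\in X^*$ such that
$$
\max_k|a_k|\le\Bigl\|\sum_ka_kf_k\Bigr\|\le(1+\ep)\max_k|a_k|
$$
for all scalars $a_k$. Define $q:X\to S$ by $qx=\sum_kf_k(x)r_k$. By duality, $\|q\|\le1+\ep$ and the image under $q$ of the open unit ball of $X$ contains the open unit ball of $S$. Lifting each $r_k$, we find $v:S\to X$ with $\|v\|<1+\ep$ and $qv=\operatorname{id}_S$.

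By Proposition~\ref{prop-constr}(iii),(iv) and the density of $(u_i)$, there is $T:Y\to X$ with $\|T\|\le2(1+\ep)$ and $\|T|_S-v\|<\ep$. Then $\|qT|_S-\operatorname{id}_S\|\le\ep(1+\ep)$. Consequently $(qT|_S)^{-1}qT$ is a projection of $Y$ onto $S$ of norm at most $2(1+\ep)^2/(1-\ep(1+\ep))$. For small $\ep$ this is less than $3$, a contradiction.
\end{proof}

\begin{claim}\label{cl-retract}
$X^*$ is a Grothendieck space.
\end{claim}

\begin{proof}
Define $\omega:S^*=\ell_\infty^n\to Y^*=\ell_1(\Delta)$ by $\omega(0)=0$ and
$$
\omega(t)(\sigma)=2^{-n}\|t\|\prod_{k=1}^n\Bigl(1+\frac{\sigma_kt_k}{\|t\|}\Bigr),\qquad t\ne0 .
$$
Then $\omega(t)$ is a positive measure of mass $\|t\|$ with $\omega(t)(r_k)=t_k$. So it is a norm-preserving extension of $t$. The map $\omega$ is positively homogeneous and Lipschitz on the unit sphere, hence Lipschitz.

We have $F^*=\ell_\infty(\N,S^*)$ and $L^*=\ell_\infty\oplus_\infty\ell_\infty(\N,Y^*)$. Define $\Omega:F^*\to L^*$ and $A:F^*\to F^*$ by
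$$
\Omega((t^i)_i)=\bigl(0,(\omega(t^i))_i\bigr),\qquad A=\tfrac12u^*\circ\Omega .
$$
For $t\in F^*$ we have
$$
j^*\Omega(t)=t,\qquad\|\Omega(t)\|\le\|t\|,\qquad\|A(t)\|\le\tfrac12\|t\|,\qquad\partial^*\Omega(t)=t-A(t).
$$
For $w\in L^*$ put
$$
\rho_m(w)=w-\sum_{k=0}^{m-1}\Omega\bigl(A^k(\partial^*w)\bigr),
$$
where $A^k$ is the $k$-th iterate of $A$. The $k$-th summand has norm at most $\frac32\,2^{-k}\|w\|$. So $\rho_m$ converges to a map $\rho$, uniformly on bounded sets. Applying $\partial^*$ makes the sum telescope:
$$
\partial^*\rho_m(w)=A^m(\partial^*w)\to0 .
$$
Thus $\rho$ takes values in $\ker\partial^*=X^*$. Each $\rho_m$ fixes the points of $X^*$, because $\Omega(0)=0$.

Finally, regard $L^*$ and $F^*$ as the spaces of bounded functions on the countable sets $\N\sqcup(\N\times\Delta)$ and $\N\times\{1,\dots,n\}$, with the supremum norms. These norms are equivalent to the original ones. The operators $u^*$ and $\partial^*$ are dominated, being adjoints of operators between $\ell_1$-spaces. The map $\Omega$ is dominated too, since for some constant $C$,
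$$
|\omega(t)(\sigma)-\omega(t')(\sigma)|\le C\sum_{k=1}^n|t_k-t'_k|,\qquad t,t'\in S^*,\ \sigma\in\Delta.
$$
Hence each $\rho_m$ is dominated, and Proposition~\ref{prop-retract} applies.
\end{proof}

The proof of Theorem~\ref{int-dual} is complete.
\end{proof}

The theorems (K) and (KP) were used in this proof only for the properties of the predual $X$. So the fact that $X^*$ is a non-reflexive Grothendieck space without $c_0$ does not depend on them.

We also note that $\partial F$ cannot be complemented in $L$. Otherwise $X$ would be isomorphic to $\ell_1$, contrary to Claim~\ref{cl-cotype}. This gives a short proof of Bourgain's theorem \cite{bou-c} that $\ell_1$ contains an uncomplemented copy of itself.

\end{document}
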